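\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calV}{\mathcal V}
\newcommand{\bfH}{\mathbf H}
\newcommand{\m}{\mathfrak m}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\RR}{RR}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ext}{Ext}
\theoremstyle{plain}
\newtheorem*{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\title[An index theorem for deformed orbifolds]{An algebraic index theorem for all deformations\\ of a quantized orbifold}
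\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The quantized convolution algebra of a symplectic orbifold has deformations which do not come from star products and are locally modeled on rational Cherednik algebras. For every formal deformation we construct all traces and a period in the cohomology of the inertia orbifold. We prove that the index is obtained by integrating the Riemann--Roch class against the exponential of the period, taken in the virtual product. For orbifolds of finite type the period classifies the deformations. This proves the smooth form of a conjecture of Dolgushev and Etingof.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

The algebraic index theorem of Fedosov \cite{Fe96} and Nest--Tsygan \cite{NT} computes the trace of a projection in a deformation quantization of a symplectic manifold. Pflaum, Posthuma and Tang \cite{PPT07} extended it to a symplectic orbifold $X$. Their algebra $A$ is the crossed product of an invariant star product with a groupoid representing $X$. The theorem has since been extended to higher cyclic cocycles \cite{PPT10} and rederived by field theoretic methods \cite{LY}, for the same algebras.

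On a manifold, every deformation of $A$ comes from varying the star product. On an orbifold this fails: each component of real codimension two of the inertia orbifold $\tilde X$ contributes a further class to the second Hochschild cohomology \cite{DE,PPTT}. In flat space these classes give the algebras of Etingof and Ginzburg \cite{EG}. Dolgushev and Etingof \cite{DE} conjectured that they are always unobstructed, which Etingof \cite{Et} showed for cotangent bundles of global quotients. In the smooth category, Halbout and Tang \cite{HT} constructed the new deformations for isotropy group $\mathbb Z_2$ and asked for an index theorem. Ramadoss and Tang \cite{RT} proved a local index formula for the trace supported on the fixed divisor. For the trace which deforms integration over $X$ they obtained only an abstract construction. Vitanov \cite{Vi} proved analogous local formulas along fixed point sets for the sheaves of Cherednik algebras of \cite{Et}.

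Here we solve the index problem for every orbifold, every deformation and every trace. Put $\K=\C((\hbar))$.

\begin{mainthm}
Let $X$ be a symplectic orbifold, and let $\calA$ be a deformation of $A$ over a local Artinian $\K$-algebra $R=\K\oplus\m$.
\begin{enumerate}
\item[(i)] For every locally constant function $f:\tilde X\to R$ there is a unique trace $\Tr_f$ on $\calA$ with $\Tr_f(\beta)=\int_{\tilde X}f\RR(\beta)$ for all Bott classes $\beta$. Every trace is of this form.
\item[(ii)] There is a natural class $\varpi=\varpi(\calA)\in H^2_\vir(X;R)$, congruent to $\varpi_0$ modulo $\m$, such that for all compactly supported $K$-theory classes $E$
\[
 \Tr_f(E)=\int_{\tilde X}f\cdot\exp(\varpi\,\diamond)\RR(E).
\]
\item[(iii)] If $X$ is of finite type, then $\calA\mapsto\varpi(\calA)-\varpi_0$ is a bijection from the isomorphism classes of deformations over $R$ onto $H^2_\vir(X;\m)$.
\end{enumerate}
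\end{mainthm}

In this statement $\RR(E)$ is the integrand of the holomorphic Lefschetz formula, and $\varpi_0\in H^2(X;\K)$ is the characteristic class of the star product, shifted by $-c_1(X)/2$. The space $H^2_\vir(X)$ is the cohomology of $\tilde X$ in degree two, after each component is shifted by its codimension. The symbol $\diamond$ denotes the virtual product of Lupercio, Uribe and Xicot\'encatl \cite{LUX,GLSUX}. The precise definitions are in Section \ref{Sec:preli}. Compact orbifolds and their cotangent bundles are of finite type.

Let us comment on the result. The operator $\varpi\,\diamond$ mixes the components of $\tilde X$, so a single trace now sees the Chern character on several of them. For $R=\K$ there is no mixing, and one recovers the integrand of \cite{PPT07} multiplied by $\exp(-c_1(\nu)/2)$, where $\nu$ is the normal bundle of $\tilde X$. This factor has to be present when the curvature is Weyl ordered, as it is here. It is trivial for cotangent bundles. Part (iii) is the Dolgushev--Etingof conjecture in the smooth setting of \cite{HT}. We do not treat its version for affine varieties, nor higher cyclic cocycles, and the Cherednik parameters are formal throughout.

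The proof has two parts. Near a single stratum we run Fedosov's construction with a bundle of Cherednik algebras, as is done in \cite{HT,Vi}. We then use Verma modules to quantize the Thom isomorphism. Thom isomorphisms play a similar role in \cite{Fe96}, and Verma modules are used to compute traces on Cherednik algebras in \cite{BEG}. In the second part we attach to $X$ a twisted copy of the normal bundle of its deepest stratum. After this, every cycle splits into a cycle in a vector bundle and a cycle with smaller isotropy. This step is inspired by the classifying spaces of singularity theory \cite{RS}.

After the preliminaries of Section \ref{Sec:preli}, we construct the traces and the period in Section \ref{Sec:traces}. Section \ref{Sec:local} treats vector bundles, Section \ref{Sec:attach} contains the attaching construction, and Section \ref{Sec:index} completes the proof and gives explicit formulas. The homological algebra is collected in two appendices.

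\section{Preliminaries}\label{Sec:preli}

Let $X$ have dimension $2n$ and be represented by a proper \'etale groupoid $G\rightrightarrows G_0$ with an invariant symplectic form. It need not be compact or reduced. We fix an invariant compatible almost complex structure. A \emph{ball} in $X$ is an open subset which is the quotient of a Darboux ball by a finite linear group.

\subsection{The inertia orbifold}
Let $\tilde X^{(k)}$ be the orbifold of tuples $(x,g_1,\dots,g_k)$ with $g_i$ in the isotropy group $G_x$, so that $\tilde X=\tilde X^{(1)}$. We say that $X$ is of \emph{finite type} if its isotropy groups have bounded order and every $\tilde X^{(k)}$ has finite dimensional cohomology. Every compact subset of $X$ has an open neighborhood of finite type, namely a generic sublevel set of a proper function.

The components $\tilde X_\alpha$ of $\tilde X$ are the \emph{sectors}. Let $\ell(\alpha)$ be the complex codimension, and let $\tilde X^\ell$ be the union of the sectors with $\ell(\alpha)=\ell$. Put
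\[
 H^j_\vir(X)=\bigoplus_\ell H^{j-2\ell}(\tilde X^\ell),\qquad\text{so that}\qquad H^2_\vir(X)=H^2(\tilde X^0)\oplus H^0(\tilde X^1).
\]
In a chart $M/\Gamma$, integration over $\tilde X$ means $|\Gamma|^{-1}\sum_g\int_{M^g}$. We identify the homology $H_\bullet(\tilde X)$ with compactly supported cohomology by Poincar\'e duality.

Let $e_1,e_2,e_3:\tilde X^{(2)}\to\tilde X$ send $(x,s,g)$ to $(x,s)$, $(x,g)$, $(x,sg)$. The virtual product is
\begin{equation}\label{eq:virtual}
 u\diamond a=(e_3)_*\Big(e_1^*u\cdot e_2^*a\cdot\eu\big(TX/(TX^s+TX^g)\big)\Big).
\end{equation}
For $u\in H^2_\vir(X)$ the operator $u\,\diamond$ maps $H_j(\tilde X)$ to $H_{j-2}(\tilde X)$. It is compatible with open embeddings and with multiplying $X$ by a ball.

\subsection{$K$-theory}
Let $B=C_c^\infty(G)$ be the convolution algebra and $K_c(X)=K_0(B)$. Its elements are represented by pairs of orbifold bundles which are isomorphic outside a compact set (see \cite{Pa}), and bundles are regarded as left modules. With $g$ the canonical automorphism on $\tilde X$, put
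\[
 \RR(E)=\frac{\ch_g(E)\,\Td(T\tilde X)}{\ch_g(\lambda_{-1}\nu^*)}.
\]
This gives an isomorphism $K_c(X)\otimes\C\cong H_{\mathrm{ev}}(\tilde X)$ (see \cite{TX}), by which we identify the two spaces. The same holds over closed subsets of $X$, with compactly supported cohomology on the right. For the zero section $i$ of a complex vector bundle, the Thom isomorphism satisfies $\RR(i_!E)=i_*\RR(E)$. The \emph{Bott classes} are the Thom classes of representations of $G_x$ at points $x$. They span $H_0(\tilde X)$.

\subsection{Quantizations and their deformations}
Choose an invariant Fedosov connection $D=\nabla+\ad\mathsf A$ on $G_0$, with the factor $\hbar^{-1}$ included in $\mathsf A$. Let $F$ be the curvature of $\nabla$, and let $\mu(\xi)$ be the Weyl ordered quadratic element with $\ad\mu(\xi)=\xi$. We normalize
\begin{equation}\label{eq:Theta}
 \Theta=\mu(F)+\nabla\mathsf A+\mathsf A^2,\qquad\varpi_0=\tfrac{i}{2\pi}[\Theta]-\tfrac12c_1(X).
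\end{equation}
The class $[\Theta]$ determines the star product up to invariant equivalence \cite{Fe96}. The crossed product $A^\hbar$ consists of the power series in $B[[\hbar]]$ with compact support, and $A=A^\hbar[\hbar^{-1}]$. For an open set $W\subset G_0$ we write $A_W$ for the algebra of $G|_W$. For an open set $U\subset X$ we write $A_U$ for the ideal belonging to the preimage of $U$.

Cochains, traces and homomorphisms are bounded in the sense of \cite{PPTT}. Spaces of commutators are taken algebraically. A superscript $+$ means that a unit is adjoined.

A \emph{deformation} $\calA$ is an associative $R$-bilinear product on $A\otimes R$ which reduces to that of $A$. Isomorphisms of deformations reduce to the identity. Along a small extension of $R$ with kernel $I$, the obstruction to lifting $\calA$ lies in $H^3(A,A)\otimes I$, and $H^2(A,A)\otimes I$ acts transitively on the isomorphism classes of lifts. Projections lift from $B$ to $A^\hbar$, and from $A$ to $\calA$. Hence each $E\in K_c(X)$ has a class in $\calA/[\calA,\calA]$, on which traces can be evaluated.

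We use three known results about the undeformed algebra.
\begin{enumerate}
\item[(Q1)] There is an isomorphism $\Ext^j_{A^e}(A,A)\cong H^j_\vir(X;\K)$, compatible with restriction to open subsets of $G_0$ \cite[Thm.~VII]{PPTT}. Only the additive statement is used. By Lemma \ref{lem:supports}, the left side is $H^j(A,A)$ for $j\ge2$.
\item[(Q2)] The cyclic cohomology in degree one is $HC^1(A)\cong H^1(\tilde X;\K)$ \cite{NPPT}.
\item[(Q3)] Each sector, of dimension $2k$ say, carries a trace on $A$ whose leading term is a nonzero multiple of $\hbar^{-k}$ times the integral over the sector. Suppose that $X$ is a ball, or that all isotropy groups act trivially on $G_0$. Then, suitably normalized, this trace sends $E$ to $\int_{\tilde X_\alpha}e^{\varpi_0}\RR(E)$.
\end{enumerate}
The last statement is a special case of \cite[Thm.~6.1]{PPT07}, whose proof goes sector by sector; see also \cite{Fe00}. The sign in \eqref{eq:Theta} is fixed by the fact that a quantized line bundle with curvature $F_L$ is a Morita equivalence between $\Theta$ on the left and $\Theta+F_L$ on the right.

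\section{Traces and periods}\label{Sec:traces}

\subsection{Restriction and stabilization}
The cochains defining $\calA$ need not be local. Nevertheless $\calA$ can be restricted to open sets.

\begin{lemma}\label{lem:restrict}
For every open $W\subset G_0$ there are a deformation $\calA_W$ of $A_W$ and a homomorphism $\calA_W\to\calA$ deforming the inclusion. If $W$ is the preimage of $U\subset X$, the image is the ideal $\calA_U=(A_U+\m\calA)^N$, for $N\gg0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:supports}, $H^j(A_W,A_W)\to H^j(A_W,A)$ is bijective for $j=2,3$. We proceed by small extensions. The obstruction for $\calA_W$ and the obstruction for $\calA$ have the same image in $H^3(A_W,A)$, so the former vanishes. The failure of a lifted map to be multiplicative is a class in $H^2(A_W,A)$, which is removed by changing the lift of $\calA_W$.

Let $J$ be the image in the second situation. A nilpotent extension of a ring with local units has local units, so $J=J^2$. Since $A_U$ is an ideal, $J\calA\subset J+\m\calA$. Hence $J\calA=J^2\calA\subset J+\m J\calA$, and iteration gives $J\calA\subset J$. Likewise $\calA J\subset J$. Therefore $(A_U+\m\calA)^N=(J+\m\calA)^N=J$.
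\end{proof}

We call any such $\calA_W$ a \emph{restriction} of $\calA$. Restriction is compatible with obstruction classes and with first order deformations. If $O$ is a symplectic ball with Moyal algebra $A_O$, then $\calA\hat\otimes A_O$ is a deformation on $X\times O$, called the \emph{stabilization} of $\calA$.

\subsection{Construction of the traces}

\begin{lemma}\label{lem:span}
Modulo $[A^\hbar,A^\hbar]$, the space $\hbar^{n+1}A^\hbar$ lies in the $\C[[\hbar]]$-span of the Bott classes. Consequently the Bott classes span $\calA/[\calA,\calA]$ over $R$.
\end{lemma}
\begin{proof}
By a partition of unity, every element is congruent modulo commutators to a sum of elements supported in charts, where we may use the Moyal product. Consider an element $ag$, with $g$ in the chart group, and take commutators with suitably cut off linear coordinates. Coordinates normal to the fixed space of $g$ remove, order by order in $\hbar$, the functions which vanish on that space. Tangential coordinates remove $\hbar$ times all tangential derivatives. So modulo $\hbar^{-1}[A^\hbar,A^\hbar]$ we are left with multiples of elements $a_gg$, one for each conjugacy class, where $a_g$ is a fixed bump function with integral one over the fixed space.

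By (Q3), the combination of Bott classes dual to the sector of $g$ is congruent to a unit times $\hbar^ka_gg$, with $k\le n$. This gives the first claim. The second follows because $\m$ is nilpotent.
\end{proof}

\begin{proposition}\label{prop:traces}
Part \textup{(i)} of the Theorem holds. The traces $\Tr_f$ are compatible with restriction, stabilization and change of $R$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:span} a trace is determined by its values on Bott classes, and these define a functional on $H_0(\tilde X)$. Everything therefore follows once $\Tr_f$ is shown to exist.

We use induction on the length of $R$, starting from the zero ring. Let $I$ be the kernel of a small extension $R\to R/I$, and choose an $R$-linear functional $T$ on $\calA$ which lifts $\Tr_f$ on $\calA/I\calA$. Then $\phi(a,b)=T([a,b])$ is a cyclic $1$-cocycle on $A$ with values in $I$.

On a ball $U$ this cocycle is exact by (Q2). So $\Tr_f$ lifts to a trace $T_U$ on $\calA_U$. By (Q3) we can correct $T_U$ so that it has the required values on Bott classes. By uniqueness, the $T_U$ are compatible with the inclusions of ideals $\calA_{U'}\subset\calA_U$ for balls $U'\subset U$. The differences $T-T_U$ take values in $I$ and hence factor through $A_U$. A partition of unity glues them to a functional $\psi:A\to I$.

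The cocycle $\phi'(a,b)=\phi(a,b)-\psi([a,b])$ vanishes if $a$ and $b$ are supported over a common ball. It also vanishes if their supports in $X$ are disjoint. Indeed, take $e$ with $eb=b$ and $ae=0$. Then $\phi'(a,eb)=\phi'(ae,b)+\phi'(ba,e)=0$. Hence $\phi'=0$, and $T-\psi$ is the desired trace.
\end{proof}

We write $\Tr_\alpha$ when $f$ is the characteristic function of a sector, and $\Tr_1$ when it is the characteristic function of $X\subset\tilde X$.

\subsection{The period}
We define $\varpi(\calA)=(\theta,c)\in H^2(\tilde X^0;R)\oplus H^0(\tilde X^1;R)$ in terms of these traces. The class $\theta$ is determined by
\begin{equation}\label{eq:theta}
 \Tr_1(a)=\int_X\theta\diamond a\qquad\text{for all }a\in H_2(\tilde X^0).
\end{equation}
The right side is the pairing of $a$ with the pull-back of $\theta$ under $g\mapsto g^{-1}$, so $\theta$ exists and is unique.

Call $(x,s)\in\tilde X^1$ \emph{generic} if all of $\Gamma=G_x$ fixes the hyperplane of $s$ pointwise. Let $U$ be a ball around such an $x$, let $D\subset U$ be the image of the hyperplane, and let $f$ be the characteristic function of the sector of $s$ in $\tilde U$. The trace $\Tr_f$ vanishes on $\calA_{U\setminus D}$, by Proposition \ref{prop:traces}. It therefore defines a functional on $K_0(B_U/B_{U\setminus D})=K_c(D)$. Let $\kappa\in K_c(D)$ be the Bott class of the hyperplane, tensored with the regular representation of $\Gamma$. Put
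\[
 c(x,s)=\Tr_f(\kappa)\big/\#\{\text{conjugates of $s$ in }\Gamma\}.
\]
Shrinking or moving the ball shows that $c$ is locally constant. The nongeneric points have codimension at least two in $\tilde X^1$, so $c$ has a constant value $c_\alpha$ on each sector. By construction, the period is compatible with restriction, stabilization, equivalence of star products and change of $R$.

\begin{lemma}\label{lem:c}
If $\ell(\alpha)=1$ and $a\in H_2(X)=H_c^{2n-2}(X)$, then $\Tr_\alpha(a)=c_\alpha\int_{\tilde X_\alpha}a$, where $a$ is pulled back to $\tilde X_\alpha$.
\end{lemma}
\begin{proof}
Let $D$ be the image of $\tilde X_\alpha$ in $X$. Both sides depend only on the restriction of $a$ to $D$. Outside a subset of codimension two, $D$ is a connected oriented manifold. So $H_c^{2n-2}(D)$ is one dimensional. It is spanned by $\RR(\kappa)$, which is concentrated on the untwisted sector. For this class the formula is the definition of $c_\alpha$.
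\end{proof}

\section{A Riemann--Roch theorem for Cherednik bundles}\label{Sec:local}

Let $Z$ be a symplectic orbifold of finite type whose isotropy groups act trivially on $TZ$. They then form a locally constant bundle of groups $\Gamma$. Let $N\to Z$ be a Hermitian orbifold bundle. A \emph{linear model} is an open disc bundle $Y\subset N$, possibly of variable radius, with a $U(1)$-invariant symplectic form for which $Z$ is symplectic with symplectic normal bundle $N$. We represent $Y$ by the action groupoid of a groupoid $G_Z$ for $Z$, and write $i:Z\to Y$ for the zero section.

\begin{proposition}\label{prop:linear}
On a linear model $Y$, for every $u\in H^2_\vir(Y;\m)$ there is a deformation $\calA$ with
\[
 \Tr_f(E)=\int_{\tilde Y}f\cdot\exp\big((\varpi_0+u)\,\diamond\big)\RR(E)\qquad\text{for all $f$ and $E$.}
\]
\end{proposition}

The proof takes up the next four subsections. Let $t$ be linear coordinates on $H^2_\vir(Y;\C)$. It suffices to treat $R=\K[t]/(t)^p$ and the tautological class $u$. We write $u=(\theta,c)$. Here $c$ is a conjugation invariant function on the \emph{reflections}, that is, on the $s\in\Gamma$ for which $N_s=(1-s)N$ has rank one. The class $\theta$ is represented by closed two-forms $\theta_g$ on $Z$, indexed by the $g\in\Gamma$ which act trivially on $N$. Put $\check\theta=\sum_g\theta_g\,g^{-1}$.

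Up to equivalence we may take all Fedosov data on $Y$ to be $U(1)$-invariant. Along $Z$ the symplectic connection then splits into a torsion free symplectic connection on $TZ$ and a unitary connection on $N$. Denote their curvatures by $F_T$ and $F_N$.

\subsection{The local model}
Let $L$ be a fiber of $N$. The algebra $H_c$ over $\C[t][\hbar]$ is generated by $\Gamma$, by commuting elements $z\in L^*$ and by commuting elements $w\in L$. The group acts on these in the natural way, and
\begin{equation}\label{eq:cherednik}
 [z,w]=\hbar\Big(\langle z,w\rangle-\sum_s c_s\,\langle z,w-s^{-1}w\rangle\,s^{-1}\Big).
\end{equation}
Ordered monomials form a basis of $H_c$ by \cite[Thm.~1.3]{EG}, whose proof does not need $\Gamma$ to act faithfully. At $t=0$ this is the crossed product of $\Gamma$ with the Weyl algebra of $L$.

An endomorphism $\xi$ of $L$ commuting with $\Gamma$ acts on the line $(1-s)L$ by a scalar $x_s(\xi)$. With dual bases $w_j$ and $z_j$, put
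\begin{equation}\label{eq:moment}
 \mu_c(\xi)=\hbar^{-1}\sum_j(\xi w_j)z_j+\tfrac12\tr\xi-\sum_sc_s\,x_s(\xi)\,s^{-1}.
\end{equation}
By \eqref{eq:cherednik}, the commutator of the first sum with $w$ is
\[
 \xi w-\sum_sc_sx_s(\xi)(w-s^{-1}w)s^{-1}.
\]
The last sum in \eqref{eq:moment} cancels the correction term. The same happens for $z$, so $\ad\mu_c(\xi)$ is the natural action of $\xi$. At $t=0$, $\mu_c(\xi)$ is the Weyl ordered Hamiltonian.

\subsection{The Fedosov construction}
Let $\bfH$ be the bundle over $Z$ whose fiber is the tensor product of $H_c$ with the Weyl algebra $\mathbb W$ of $TZ$. We complete it for the degree in which linear generators have degree one and $\hbar$ has degree two. The connection $\nabla$ acts by derivations, and $\nabla^2=\ad(\mu(F_T)+\mu_c(F_N))$.

Let $\mathfrak l\subset\bfH$ consist of the $\Gamma\times U(1)$-invariant elements which are central modulo $\hbar$. It is closed under $\hbar^{-1}[\,,\,]$ by the Jacobi identity, and under Fedosov's operators $\delta$ and $\delta^{-1}$ in the directions of $Z$. It contains $\hbar\mu(F_T)$, $\hbar\mu_c(F_N)$ and $\hbar\check\theta$. Hence Fedosov's recursion can be carried out in $\mathfrak l$. It yields $\mathsf A\in\hbar^{-1}\Omega^1(Z,\mathfrak l)$, with $\ad\mathsf A=-\delta+(\text{terms of positive degree})$, such that
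\begin{equation}\label{eq:fedosov}
 \mu(F_T)+\mu_c(F_N)+\nabla\mathsf A+\mathsf A^2=\Theta|_Z-2\pi i\,\check\theta .
\end{equation}
The right side is closed and central, as the recursion requires.

The solution is determined by $\delta^{-1}\mathsf A$. We take this to be the symmetrized lift of the corresponding term in the restriction to $Z$ of the Fedosov connection of $Y$. Then $D=\nabla+\ad\mathsf A$ equals that restriction at $t=0$. As usual, flat sections correspond bijectively to sections which do not involve the generators of $\mathbb W$.

Form the crossed product of the sheaf of flat sections with $G_Z$, identifying isotropy arrows with the corresponding elements of $\Gamma\subset\bfH$. Call the result $\hat\calA$. At $t=0$ it is the formal completion $\hat A^\hbar$ of $A^\hbar$ along $Z$.

We now use Lemma \ref{lem:completion} in the obstruction argument of Lemma \ref{lem:restrict}. This gives a deformation $\calA$ over $R$ and a homomorphism $\calA\to\hat\calA[\hbar^{-1}]$ deforming the completion map. Both are given by cochains with poles of bounded order in $\hbar$. After substituting $t=\hbar^Mt'$ with $M$ large, both are therefore defined over
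\[
 S=\C[[\hbar]][t']/(t')^p.
\]
We write $\calA_S$ for this form of $\calA$.

\subsection{The Verma bimodule}
The left ideal $\bfH z$ generated by $L^*$ is stable under right multiplication by $U(1)$-invariant elements, and hence under $D$. The $U(1)$-invariant part of $\bfH/\bfH z$ is the algebra $\mathbb W\otimes\C\Gamma$, which acts on $\bfH/\bfH z$ from the right. Taking flat sections and crossed products, we obtain an algebra $\calB$ on $Z$ and an $S$-flat $\calA_S$-$\calB$-bimodule $\calV$.

Modulo the maximal ideal of $S$, the algebra $\calB$ is the convolution algebra $B_Z$. The bimodule $\calV$ becomes the quotient $V$ of $B_Y$ by the left ideal generated by the complex linear fiber coordinates. Its elements are formal power series in the conjugate fiber coordinates.

The algebra $\calB$ is a Fedosov algebra whose connection has coefficients in the center of $\C\Gamma$. To find its curvature $\Theta_Z$, reduce \eqref{eq:fedosov} modulo $\bfH z$ and use \eqref{eq:moment}. This gives
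\[
 \Theta_Z=\Theta|_Z-2\pi i\,\check\theta-\tfrac12\tr F_N+\sum_sc_s\,x_s(F_N)\,s^{-1},
\]
and therefore
\begin{equation}\label{eq:periodZ}
 \tfrac i{2\pi}[\Theta_Z]-\tfrac12c_1(Z)=\varpi_0+\sum_g\theta_g\,g^{-1}+\sum_sc_s\,c_1(N_s)\,s^{-1}.
\end{equation}
Let $\varpi_Z\in H^2(\tilde Z;R)$ be the class whose component at $g$ is the coefficient of $g^{-1}$ in \eqref{eq:periodZ}.

We claim that the class of $E\in K_c(Z)$ in $\calB[\hbar^{-1}]$ modulo commutators is
\begin{equation}\label{eq:indexZ}
 \sum_jr_j\beta_j,\qquad\text{where}\quad\sum_jr_j\RR(\beta_j)=\big[\exp(\varpi_Z\,\diamond)\RR(E)\big]_0 .
\end{equation}
Here the $\beta_j$ are Bott classes, $r_j\in R$, and $[\;]_0$ is the component in $H_0(\tilde Z)$.

By Lemma \ref{lem:span} and Proposition \ref{prop:traces}, it suffices to check this on traces. Pass to the finite covering of $Z$ which parametrizes the irreducible characters of $\Gamma$. Replacing central elements by their eigenvalues gives an ordinary Fedosov connection on this covering, and $\calB$ is a direct summand of its crossed product. So (Q3) applies for numerical values of $t$. It applies for formal $t$ as well, because both sides are polynomial in $t$ in each order of $\hbar$. Finally, multiplying an isotypic Chern character $\ch_h$ by the eigenvalue of $\sum_gv_gg^{-1}$ gives $\sum_gv_g\ch_{g^{-1}h}$. This is the operation $v\,\diamond$ on $\tilde Z$, and \eqref{eq:indexZ} follows.

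\subsection{Proof of Proposition \ref{prop:linear}}
After multiplication by a power $\hbar^q$, the relation $E=\sum r_j\beta_j$ holds in $\calB/[\calB,\calB]$. Apply Lemma \ref{lem:transfer} over $S/\hbar^k$. It shows that
\[
 \hbar^q\Big(i_!E-\sum_jr_j\,i_!\beta_j\Big)
\]
lies in $[\calA_S,\calA_S]+\hbar^k\calA_S$ for every $k$.

Iterating Lemma \ref{lem:span} shows that $\hbar^{(n+1)p}\calA_S$ lies in the $S$-span of commutators and Bott classes. Hence the values of each $\Tr_\alpha$ on $\calA_S$ have poles of bounded order. Letting $k\to\infty$ gives $\Tr_\alpha(i_!E)=\sum r_j\Tr_\alpha(i_!\beta_j)$. Since the $i_!\beta_j$ are Bott classes,
\[
 \Tr_f(i_!E)=\int_{\tilde Y}f\cdot i_*\exp(\varpi_Z\,\diamond)\RR(E).
\]

As $i_!$ is bijective and $\RR(i_!E)=i_*\RR(E)$, it remains to show that
\[
 (\varpi_0+u)\diamond i_*a=i_*(\varpi_Z\diamond a).
\]
This is clear for the terms $\varpi_0$ and $\theta$. Let $s$ be a reflection. The Thom class of $N^g$ restricts on $N^g\cap N^s$ to the Thom class of that bundle times $\eu(N^g/N^g\cap N^s)$. By the exact sequence
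\[
 0\to N^g/(N^g\cap N^s)\to N/N^s\to N/(N^s+N^g)\to0,
\]
this Euler class and the one in \eqref{eq:virtual} multiply to $c_1(N_s)$. Push-forward to $N^{sg}$ then produces the Thom class of $N^{sg}$. This is the required identity. \qed

\subsection{Twisted linear models}
Call a linear model \emph{twisted} if $Z=Z'\times\C\PP^m$ and $N=N'\boxtimes\mathcal O(1)$ with $m\ge1$. For any $X$, the period of first order deformations is a linear map
\[
 \lambda_X:H^2(A,A)\longrightarrow H^2_\vir(X;\K).
\]
Since the period commutes with change of $R$, changing a lift along a small extension by a class $\eta$ changes its period by $\lambda_X(\eta)$.

\begin{corollary}\label{cor:twisted}
The Theorem holds for twisted linear models, and $\lambda_Y$ is bijective.
\end{corollary}
\begin{proof}
We first show that the deformation of Proposition \ref{prop:linear} has period $\varpi_0+u$. For the component $\theta$ this is \eqref{eq:theta}. For $c_\alpha$, apply Lemma \ref{lem:c} to the class $a$ of a line in $\C\PP^m$, placed in the zero section over the relevant component of $Z'$. The integral $\int_{\tilde Y_\alpha}a$ is a positive multiple of the degree of $N_s$ on that line. This degree is one, so the two values of $c_\alpha$ agree.

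Hence the period map is surjective for every $R$, and in particular so is $\lambda_Y$. By (Q1) and finite dimensionality, $\lambda_Y$ is bijective. Induction on the length of $R$ now shows that the period map is injective. So every deformation is one of those in Proposition \ref{prop:linear}.
\end{proof}

\section{Reduction to linear models}\label{Sec:attach}

\begin{proposition}\label{prop:attach}
Let $X$ be of finite type, with maximal isotropy order $d$. There are a symplectic ball $O$ and a symplectic orbifold $Y$ with open subsets $Y_0=X\times O$, $Y_1$ and $Y_2$, all of finite type, such that:
\begin{enumerate}
\item[(a)] $Y=Y_0\cup Y_1$, the orbifold $Y_1$ is a twisted linear model, and the isotropy groups of $Y_2$ have order less than $d$;
\item[(b)] $Y_0\cap Y_1$ is of finite type, and $H^\bullet(\tilde Y_1)\to H^\bullet(\tilde Y_0\cap\tilde Y_1)$ is surjective;
\item[(c)] the image of $H_\bullet(\tilde Y_0)$ in $H_\bullet(\tilde Y)$ lies in the sum of the images of $H_\bullet(\tilde Y_1)$ and $H_\bullet(\tilde Y_2)$.
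\end{enumerate}
\end{proposition}
\begin{proof}
Let $Z'\subset X$ be the set of points with isotropy of order $d$. It is a closed symplectic suborbifold whose isotropy groups act trivially on $TZ'$. Let $N'$ be its normal bundle, equipped with a unitary connection. By the equivariant symplectic neighborhood theorem, a neighborhood of $Z'$ is a disc bundle $N'_\rho$ with the coupling form. Here the radius $\rho$ is a sufficiently small positive function on $Z'$.

Put $m=n+1$, $Z=Z'\times\C\PP^m$ and $N=N'\boxtimes\mathcal O(1)$. Choose on $\mathcal O(1)$ a unitary connection which is trivial over a ball $O\subset\C\PP^m$. After shrinking $\rho$, the coupling form is symplectic on $Y_1=N_\rho$. Over $O$ it is the product form on $N'_\rho\times O$. Glue $Y_0=X\times O$ and $Y_1$ along this open set to obtain $Y$.

The result is Hausdorff. Indeed, suppose that a sequence $(v_k,b_k)$ in $N'_\rho\times O$ converges in both pieces. Convergence in $Y_0$ puts $\lim b_k$ in $O$, and convergence in $Y_1$ then puts $\lim v_k$ in $N'_\rho$.

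The suborbifold $Z$ is closed in $Y$, and we set $Y_2=Y\setminus Z$. Then (a) holds. The map in (b) is the restriction from $\tilde Z'\times\C\PP^m$ to $\tilde Z'$, which is surjective. Each $\tilde Z'^{(k)}$ is finitely covered by a union of components of $\tilde X^{(k+d)}$, so $Z'$ is of finite type. The Mayer--Vietoris and Gysin sequences give the same for $Y$ and $Y_2$.

For (c) we use the exact sequence
\[
 H_\bullet(\tilde Y_2)\longrightarrow H_\bullet(\tilde Y)\overset{\partial}{\longrightarrow}H_{\bullet-2r}(\tilde Z).
\]
Here $r$ is the rank of $N^g$ on the component of $\tilde Z$ in question, and $\partial$ is intersection with $\tilde Z$. A class coming from $\tilde Y_0$ is mapped to a class of the form $b\times[\mathrm{pt}]$. On $H_\bullet(\tilde Y_1)=H_\bullet(\tilde Z)$ the map $\partial$ is the cap product with the Euler class
\[
 \eu(N^g)=\sum_jc_j(N'^g)\,h^{r-j},\qquad h=c_1(\mathcal O(1)).
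\]
Let $\sum_k\sigma_k$ be the inverse of the total Chern class of $N'^g$, and put
\[
 b'=\sum_k(\sigma_k\cap b)\times[\C\PP^{r+k}].
\]
This makes sense because only terms with $r+k\le n$ occur. We have
\[
 \eu(N^g)\cap b'=\sum_{j,k}\big(c_j(N'^g)\,\sigma_k\cap b\big)\times[\C\PP^{j+k}]=b\times[\mathrm{pt}].
\]
So the given class differs from a class in $\tilde Y_1$ by an element of $\ker\partial$, which proves (c).
\end{proof}

We record two consequences. By (a) and (b) there is an exact sequence
\begin{equation}\label{eq:MV}
 0\to H^j_\vir(Y)\to H^j_\vir(Y_0)\oplus H^j_\vir(Y_1)\to H^j_\vir(Y_0\cap Y_1)\to0,
\end{equation}
and every cohomology class on $\tilde Y_0$ extends to $\tilde Y$. Dually to (c), we have
\begin{equation}\label{eq:vanish}
 \text{a class in $H^\bullet_\vir(Y)$ which vanishes on $Y_1$ and $Y_2$ vanishes on $Y_0$.}
\end{equation}

We represent $Y$ by a groupoid containing the given groupoids of $Y_0$ and $Y_1$ as restrictions to open sets of objects. Since classes in $H^2$ extend from $Y_0$, we can choose a star product on $Y$ whose restriction to $Y_0$ is equivalent to the stabilization of the given one.

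\section{The algebraic index for deformed orbifolds}\label{Sec:index}

\subsection{Proof of the Theorem}
Part (i) is Proposition \ref{prop:traces}. In Steps 1 to 3, $X$ is of finite type. Each of these steps uses induction on the maximal isotropy order $d$, for all dimensions at once, with $Y$ as in Proposition \ref{prop:attach}. The induction starts because $Y_2$ is empty for $d=1$. We identify Hochschild cohomology with $H_\vir$ by (Q1).

\smallskip\noindent\emph{Step 1: $\lambda_X$ is bijective.}
By finite dimensionality and Lemma \ref{lem:stab}, it suffices to show that $\lambda_{Y_0}$ is injective. On $Y_1$ the map $\lambda$ is bijective by Corollary \ref{cor:twisted}. By (b) it is then surjective, and hence bijective, on $Y_0\cap Y_1$.

Suppose that $\lambda_{Y_0}(\eta)=0$. Then $\eta$ vanishes on $Y_0\cap Y_1$. By \eqref{eq:MV} it extends to a class $\eta_Y$ which vanishes on $Y_1$. The class $\lambda_Y(\eta_Y)$ vanishes on $Y_0$ and on $Y_1$, so it is zero by \eqref{eq:MV}. By induction $\lambda_{Y_2}$ is injective, so $\eta_Y$ vanishes on $Y_2$. Now \eqref{eq:vanish} gives $\eta=0$.

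\smallskip\noindent\emph{Step 2: the map $\calA\mapsto\varpi(\calA)-\varpi(A)$ is a bijection onto $H^2_\vir(X;\m)$.}
We use an outer induction on the length of $R$. Assume the claim over $R$ for all orbifolds of finite type, and let $R'\to R$ be a small extension. By Step 1 it suffices to show that every deformation $\calA$ over $R$ lifts to $R'$.

Extend the class $\varpi(\calA)-\varpi(A)$ from $Y_0$ to $Y$, and let $\calA_Y$ be the corresponding deformation over $R$. Its restriction to $Y_0$ has the same period as the stabilization of $\calA$, so the two are isomorphic. The obstruction to lifting $\calA_Y$ vanishes on $Y_1$ by Corollary \ref{cor:twisted}, and on $Y_2$ by induction on $d$. By \eqref{eq:vanish} it vanishes on $Y_0$. By Lemma \ref{lem:stab} the obstruction for $\calA$ vanishes too.

\smallskip\noindent\emph{Step 3: the index formula.}
Given $\calA$, choose $\calA_Y$ as in Step 2, and extend $f$ to a locally constant function on $\tilde Y$. Both sides of the formula in (ii) are linear in $a=\RR(E)$ and compatible with stabilization and restriction. So we may compute them on $Y$, for the image of $a\times[\mathrm{pt}]$. By (c) this image is the sum of a class from $\tilde Y_1$ and a class from $\tilde Y_2$. The formula holds for the first by Corollary \ref{cor:twisted} and for the second by induction.

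In the same way, the difference between the period of the undeformed algebra on $Y$ and the class \eqref{eq:Theta} vanishes on $Y_1$ and $Y_2$. By \eqref{eq:vanish} it vanishes on $Y_0$. Hence $\varpi(A)=\varpi_0$, which completes (ii) and (iii) for finite type.

\smallskip\noindent\emph{Step 4: general $X$.}
Traces and periods were defined without finiteness assumptions. Every $K$-theory class and every homology class comes from an open subset of finite type. So (ii) follows by restriction. \qed

\subsection{The conjecture of Dolgushev and Etingof}
Passing to the limit over Artinian quotients in (iii) gives the following.

\begin{corollary}
If $X$ is of finite type, the deformations of $A$ are unobstructed. There is a universal deformation over the formal neighborhood of $\varpi_0$ in $H^2_\vir(X;\K)$. In the coordinates given by the period, all indices are polynomials of degree at most $n$.
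\end{corollary}

\subsection{Global quotients}
Let $X=M/\Gamma$, with $\Gamma$ finite and acting effectively on a connected manifold $M$. Let $\varpi=(\theta,c)$. For $s\in\Gamma$ put $\mathbf D_s=\sum_Dc_{s,D}[D]\in H^2(M;R)$, where $D$ runs through the components of $M^s$ of codimension two. After push-forward to $M$, the operator $c\,\diamond$ becomes multiplication by $\sum_s\mathbf D_s\,s$. If $f$ is given by a class function on $\Gamma$, the Theorem therefore reads
\[
 \Tr_f(E)=\frac1{|\Gamma|}\sum_{k\ge0}\frac1{k!}\sum_{s_1,\dots,s_k,g}f(s_1\cdots s_kg)\int_{M^g}\mathbf D_{s_1}\cdots\mathbf D_{s_k}\,e^\theta\RR_g(E).
\]

Take $\Gamma=\{1,s\}$, with a connected fixed divisor $D$ whose normal bundle has Chern class $x$. Put
\[
 a_1=e^\theta\ch(E)\Td(M),\qquad a_s=e^\theta\,\frac{\ch_s(E)\Td(D)}{1+e^{-x}}.
\]
Summing the series gives
\begin{align*}
 \Tr_1(E)&=\frac12\int_Ma_1+\frac12\int_D\Big(\frac{\cosh(cx)-1}{x}\,a_1+\sinh(cx)\,a_s\Big),\\
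 \Tr_D(E)&=\frac12\int_D\Big(\frac{\sinh(cx)}x\,a_1+\cosh(cx)\,a_s\Big).
\end{align*}
The second trace is of the kind studied in \cite{RT}. The first is the kind for which only an abstract construction was given there.

\appendix
\section{Hochschild cohomology with supports}

We work with bornological bimodules and resolutions with bounded linear splittings, as in \cite{PPTT}. Let $\bar A_W$ denote the sections on $G|_W$ without support condition.

\begin{lemma}\label{lem:supports}
For $M=A_W$ and for $M=A$ there are natural isomorphisms
\[
 H^j(A_W,M)\cong\Ext^j_{A_W^e}(A_W,M)\cong H^j(A_W,\bar A_W),\qquad j\ge2.
\]
The same holds over $\C[[\hbar]]$. It also holds for the formal completion along a suborbifold, with the corresponding sections without support condition on the right.
\end{lemma}
\begin{proof}
Choose a locally finite partition of unity $\rho_k\in C_c^\infty(W)$, and functions $\chi_k\in C_c^\infty(W)$ equal to one near the support of $\rho_k$. The map $a\mapsto\sum\chi_k\otimes\rho_ka$ and its mirror image show that $A_W$ is projective as a right and as a left $A_W^+$-module. So the modules $A_W^{\hat\otimes(j+2)}$ form a projective resolution of $A_W$. Bimodule maps $A_W\hat\otimes A_W\to M$ are exactly the maps $a\otimes b\mapsto amb$ with $m\in\bar A_W$. This gives the second isomorphism.

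Next, $H^j(A_W,M)=\Ext^j(A_W^+,M)$. The trivial bimodule $\K=A_W^+/A_W$ has a projective resolution of length two, namely the tensor square of $A_W\to A_W^+$. By the long exact sequence it suffices to show that $\Ext^2(\K,M)=0$. This group vanishes if every $m\in\bar A_W$ is a sum $m'+m''$ with $m'A_W\subset A_W$ and $A_Wm''\subset A_W$. Take
\[
 m'=\sum_{k\le l}\rho_km\rho_l,\qquad m''=\sum_{k>l}\rho_km\rho_l.
\]
The other cases are proved in the same way.
\end{proof}

\begin{lemma}\label{lem:stab}
Stabilization is injective on $H^j(A,A)$ for $j\ge2$.
\end{lemma}
\begin{proof}
On $\Ext$ groups, stabilization is the tensor product with $A_O$. To invert it from the left, regard $A\hat\otimes A_O$ as an $A$-bimodule. Precompose with $a\mapsto a\otimes\chi$, for a bump function $\chi$ on $O$, and postcompose with evaluation at a point where $\chi=1$.
\end{proof}

\begin{lemma}\label{lem:completion}
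On a linear model, the map $H^j(A^\hbar,A^\hbar)\to H^j(A^\hbar,\hat A^\hbar)$ becomes bijective after inverting $\hbar$, for $j\ge2$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:supports} we may drop the support conditions on the coefficients. The two complexes are then $C^\bullet(B,\bar B)[[\hbar]]$ and $C^\bullet(B,\hat B)[[\hbar]]$, with deformed differentials. Here $\bar B=C^\infty(G)$, and $\hat B$ consists of the Taylor series along $Z$. Both complexes are torsion free and $\hbar$-adically complete. We compare the spectral sequences of the $\hbar$-adic filtration.

For $\bar B$, the first term consists of the multivector fields on $\tilde Y$, tensored with the top exterior power of the normal bundle \cite[Thm.~V]{PPTT}. Its differential is the Poisson differential of $\tilde Y$, as one sees from the Koszul complex in a Darboux chart (cf.\ \cite{NPPT}). So the symplectic form identifies it with the de Rham complex of $\tilde Y$, with degrees shifted by the codimension.

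For $\hat B$, put $C=C_c^\infty(G_0)$. Averaging with a cut-off function makes $B$ a bimodule summand of $B\otimes_CB$. Hence $H^\bullet(B,-)$ is a natural direct summand of $H^\bullet(C,-)$ on these coefficients. Connes' Koszul resolution \cite{Co} computes $H^\bullet(C,\hat B)$ as the Taylor series along $Z$ of the sections which make up $H^\bullet(C,\bar B)$. Therefore the map of first terms is the Taylor expansion along $\tilde Z$, from the de Rham complex of $\tilde Y$ onto the formal de Rham complex.

Since $\tilde Y$ is a disc bundle over $\tilde Z$, both complexes have cohomology $H^\bullet(\tilde Z)$. So the mapping cone has vanishing second term. For every cocycle $x$ in the cone this gives $\hbar x=dy+\hbar^2x'$, with $x'$ again a cocycle. By iteration and completeness, $\hbar x$ is exact.
\end{proof}

\section{The Thom map on traces}

We keep the notation $B_Y$, $B_Z$ and $V$ of Section \ref{Sec:local}. This appendix is purely algebraic, and no boundedness is required.

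\begin{lemma}\label{lem:transfer}
Let $S$ be a local Artinian $\C$-algebra with maximal ideal $\mathfrak n$. Let $\calA$ and $\calB$ be $S$-flat algebras reducing to $B_Y$ and $B_Z$, and let $\calV$ be an $S$-flat bimodule reducing to $V$. Then there is an $S$-linear map
\[
 T:\calB/[\calB,\calB]\longrightarrow\calA^+/[\calA^+,\calA^+]
\]
which sends the class of $E\in K_c(Z)$ to the class of $i_!E$.
\end{lemma}
\begin{proof}
\emph{Resolutions.} Let $\bar P$ be the Koszul complex of the tautological section of $N$, with terms the compactly supported sections of $\Lambda^jN^*$ on the groupoid of $Y$. It consists of projective left $B_Y^+$-modules, and $B_Z$ acts on it from the right by pull-back. It resolves $V$, because it does so on formal series in the fiber directions and is contractible on functions which are flat along $Z$. By flatness over $S$, the module $\calV$ has a finite projective resolution $P$ over $\calA^+$, whose reduction is homotopy equivalent to $\bar P$.

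Call a map of projective modules \emph{finite} if its image lies in a finitely generated submodule. Finite maps form an ideal. Finite endomorphisms have a trace in $\calA^+/[\calA^+,\calA^+]$, and $\tr(fg)=\tr(gf)$ as soon as one factor is finite.

\emph{Definition of $T$.} We claim that the action of each $b\in\calB$ on $\calV$ lifts to a finite chain map $f_b$ of $P$. Modulo $\mathfrak n$ this is clear: multiply the pull-back of $b$ by an invariant cut-off function which equals one near $Z$. Lifting a homotopy, we see that $b$ has a lift which is congruent modulo $\mathfrak n$ to a finite map. If $\mathfrak n^k=0$, a product of $k$ such lifts is finite. The claim follows because $\calB$ has local units, so that $\calB=\calB^k$.

The supertrace $\Str(f_bf_{b'})$ does not change when one factor is changed by a homotopy, since the other factor is finite. It is therefore well defined, symmetric and balanced over $\calB$. As $\calB\otimes_\calB\calB=\calB$, there is a trace $T$ on $\calB$ with $T(bb')=\Str(f_bf_{b'})$. The same construction applies to matrices over $\calB$ and to direct summands of sums of copies of $\calV$.

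\emph{The class of $E$.} Represent $E$ by a complex $Q=(u:Q_0\to Q_1)$ of finitely generated projective $\calB^+$-modules, where $u$ has an inverse $v$ modulo $\calB$. For every $k\ge1$, the class of $E$ in $\calB/[\calB,\calB]$ is
\[
 \tr(1-vu)^k-\tr(1-uv)^k .
\]
Resolve the two modules $\calV\otimes_{\calB^+}Q_j$, lift $u$, and let $C$ be the resulting total complex. A lift of $v$ gives a homotopy from the identity of $C$ to a triangular chain map $g$, whose diagonal entries lift $1-vu$ and $1-uv$. After a further homotopy these entries are finite. Then $g^2$ is finite and homotopic to the identity.

It follows that $C$ is a retract, up to homotopy, of a bounded complex of finitely generated free modules. So $C$ is perfect and has a class $[C]\in K_0(\calA^+)$. The trace of this class is
\[
 \Str(g^2g^2)=T\big(\tr(1-vu)^4-\tr(1-uv)^4\big)=T(E).
\]
Modulo $\mathfrak n$, the complex $C$ is the tensor product of the Koszul complex with the pull-back of $Q$, which represents $i_!E$. Since $K_0(\calA^+)=K_0(B_Y^+)$, we conclude that $[C]=i_!E$.
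\end{proof}

\begin{thebibliography}{GLSUX}
\bibitem[BEG]{BEG} Yu.~Berest, P.~Etingof, V.~Ginzburg, \emph{Morita equivalence of Cherednik algebras}, J. Reine Angew. Math. 568 (2004).
\bibitem[Co]{Co} A.~Connes, \emph{Noncommutative differential geometry}, Publ. Math. IH\'ES 62 (1985).
\bibitem[DE]{DE} V.~Dolgushev, P.~Etingof, \emph{Hochschild cohomology of quantized symplectic orbifolds and the Chen--Ruan cohomology}, Int. Math. Res. Not. (2005), arXiv:math/0410562.
\bibitem[EG]{EG} P.~Etingof, V.~Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002).
\bibitem[Et]{Et} P.~Etingof, \emph{Cherednik and Hecke algebras of varieties with a finite group action}, Mosc. Math. J. 17 (2017).
\bibitem[Fe96]{Fe96} B.~Fedosov, \emph{Deformation quantization and index theory}, Akademie Verlag, 1996.
\bibitem[Fe00]{Fe00} B.~Fedosov, \emph{On $G$-trace and $G$-index in deformation quantization}, Lett. Math. Phys. 52 (2000).
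\bibitem[GLSUX]{GLSUX} A.~Gonz\'alez, E.~Lupercio, C.~Segovia, B.~Uribe, M.~Xicot\'encatl, \emph{Chen--Ruan cohomology of cotangent orbifolds and Chas--Sullivan string topology}, Math. Res. Lett. 14 (2007).
\bibitem[HT]{HT} G.~Halbout, X.~Tang, \emph{Dunkl operator and quantization of $\mathbb Z_2$-singularity}, J. Reine Angew. Math. 673 (2012), arXiv:0908.4301.
\bibitem[LUX]{LUX} E.~Lupercio, B.~Uribe, M.~Xicot\'encatl, \emph{The loop orbifold of the symmetric product}, J. Pure Appl. Algebra 211 (2007).
\bibitem[LY]{LY} S.~Li, P.~Yang, \emph{Topological quantum mechanics on orbifolds and orbifold index}, arXiv:2403.07590.
\bibitem[NPPT]{NPPT} N.~Neumaier, M.~Pflaum, H.~Posthuma, X.~Tang, \emph{Homology of formal deformations of proper \'etale Lie groupoids}, J. Reine Angew. Math. 593 (2006).
\bibitem[NT]{NT} R.~Nest, B.~Tsygan, \emph{Algebraic index theorem}, Comm. Math. Phys. 172 (1995).
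\bibitem[Pa]{Pa} J.~Pardon, \emph{Enough vector bundles on orbispaces}, Compos. Math. 158 (2022).
\bibitem[PPT07]{PPT07} M.~Pflaum, H.~Posthuma, X.~Tang, \emph{An algebraic index theorem for orbifolds}, Adv. Math. 210 (2007), arXiv:math/0507546.
\bibitem[PPT10]{PPT10} M.~Pflaum, H.~Posthuma, X.~Tang, \emph{Cyclic cocycles on deformation quantizations and higher index theorems}, Adv. Math. 223 (2010).
\bibitem[PPTT]{PPTT} M.~Pflaum, H.~Posthuma, X.~Tang, H.-H.~Tseng, \emph{Orbifold cup products and ring structures on Hochschild cohomologies}, Commun. Contemp. Math. 13 (2011), arXiv:0706.0027.
\bibitem[RS]{RS} R.~Rim\'anyi, A.~Sz\H{u}cs, \emph{Pontrjagin--Thom-type construction for maps with singularities}, Topology 37 (1998).
\bibitem[RT]{RT} A.~Ramadoss, X.~Tang, \emph{Hochschild (co)homology of the Dunkl operator quantization of $\mathbb Z_2$-singularity}, Int. Math. Res. Not. (2012), arXiv:1010.4807.
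\bibitem[TX]{TX} J.-L.~Tu, P.~Xu, \emph{Chern character for twisted $K$-theory of orbifolds}, Adv. Math. 207 (2006).
\bibitem[Vi]{Vi} A.~Vitanov, \emph{Trace densities and algebraic index theorems for sheaves of formal Cherednik algebras}, arXiv:2007.01385.
\end{thebibliography}
\end{document}
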